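\documentclass[11pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{times}
\usepackage[british]{babel}
\usepackage{enumerate}
\usepackage[margin=2.1cm]{geometry}
\usepackage[colorlinks]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\rO}{\mathrm{O}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\db}{\bar\partial}
\newcommand{\eps}{\varepsilon}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
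\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title{The $h$-principle for quaternion-K\"ahler structures on open $8$-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\vspace{-1cm}
\begin{abstract}
We prove that every $\Sp(2)\Sp(1)$-structure on an open $8$-manifold is homotopic to a torsion-free one, with full holonomy and any prescribed non-zero scalar curvature. Hence an open $8$-manifold carries a metric with holonomy $\Sp(2)\Sp(1)$ if and only if it is spin and has a field of oriented $3$-planes. Every closed $8$-manifold with an $\Sp(2)\Sp(1)$-structure becomes quaternion-K\"ahler (QK), with either sign of scalar curvature, once a point is removed.

The metrics are induced by immersions into a universal QK orbifold. We build it around a $4$-dimensional core, whose isotropy groups account for the topology in dimensions five to seven. The integrability condition is solved on the twistor space, by an iteration whose constants do not depend on the volume.
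\end{abstract}

\tableofcontents

\section{Introduction}

This paper answers, for open $8$-manifolds, the question of which homotopy classes of $\Sp(2)\Sp(1)$-structures contain a torsion-free representative: \emph{all of them do, and the scalar curvature can be any non-zero constant} (Theorem~\ref{thm:main}). Here \emph{open} means connected, non-compact and without boundary, and nothing else is assumed about the topology. The metrics are not claimed to be complete; in the positive case Myers' theorem forbids it.

Fowdar and S\'a Earp \cite{FS} introduced the harmonic flow of $\Sp(2)\Sp(1)$-structures in order to deform a given structure towards one of least torsion. Their motivation was the scarcity of torsion-free structures. Only three compact $8$-manifolds have one with positive scalar curvature \cite{PS}, and proofs of the corresponding LeBrun--Salamon conjecture in all dimensions have recently appeared \cite{OAI,HLW}. Our result shows that, in dimension eight, these topological restrictions disappear on deleting a single point. The analogous question for almost complex structures on open manifolds was studied by Landweber and Adachi \cite{La,Ad}, under bounds on the homotopy dimension, and has just been answered in \cite{GLA}. That approach uses Haefliger's classifying space \cite{Hae}, and it depends on all complex manifolds being locally isomorphic. QK metrics have local invariants and are real-analytic, so that a germ determines all its continuations. They are also overdetermined: local solutions depend on functions of five variables \cite{Br}, whereas an open $8$-manifold may need cells of dimension seven. Non-compact examples are known from quotients, deformations and thickenings of special submanifolds \cite{GL,Le89,Le91,Bi}, but we know of no earlier existence theorem for arbitrary open $8$-manifolds.

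Section~\ref{sec:prelim} recalls the twistor construction and singles out an open class of $4$-planes in $\HH^2$, which we call admissible. Section~\ref{sec:universal} is topological. We join two compact $4$-orbifolds by an arc, and construct over their union $X$ an $\Sp(2)\Sp(1)$-bundle which is universal for $7$-dimensional complexes. One of the orbifolds is the quotient of a homotopy $7$-sphere by an almost free $\SO(3)$-action, of the kind discovered by Oliver \cite{Ol} and Grove--Ziller \cite{GZ}.

Sections~\ref{sec:approx} and \ref{sec:integrability} contain the analysis. Convex integration gives an approximate QK structure on a thin $8$-dimensional neighbourhood of $X$. Admissibility makes a domain in its twistor space $2$-convex, and on that domain we correct the approximate holomorphic contact form to a genuine one. In Section~\ref{sec:main} we recover a QK orbifold from the twistor lines, and immerse open manifolds into it by the theorem of Gromov and Phillips.

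\section{Preliminaries on \texorpdfstring{$\Sp(2)\Sp(1)$}{Sp(2)Sp(1)}-structures}\label{sec:prelim}

Write $K=\Sp(2)\Sp(1)\subset\SO(8)$. This group preserves the $2$-sphere of complex structures $I$ on $\HH^2$ given by right multiplication by unit imaginary quaternions. Thus a rank $8$ bundle $T$ with structure group $K$, or \emph{$K$-bundle}, determines an oriented Euclidean bundle $\cQ\subset\mathrm{End}\,T$ of rank $3$ and a $\cQ$-valued $2$-form $\omega=\sum\omega_i\otimes I_i$. Conversely, $\omega$ determines the $K$-structure. We identify $\mathfrak{so}(\cQ)$ with $\cQ$ by the cross product. A $K$-structure on an $8$-manifold is \emph{torsion-free}, or QK, if the Levi-Civita connection preserves it. In that case $\cQ$ has curvature $\nu\omega$, where the constant $\nu$ is a universal non-zero multiple of the scalar curvature \cite{Sa}, \cite[Ch.~14]{Be}.

Bundles, tensors and local estimates on an orbifold are always understood in its uniformising charts. If $X$ is the quotient of a space by an almost free action of a compact group, $BX$ denotes the Borel construction.

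\subsection{Twistor spaces}

Consider a $K$-structure on an $8$-orbifold, an arbitrary metric connection $A$ on $\cQ$, and a constant $\nu\ne0$. The twistor space $Z$ is the unit sphere bundle of $\cQ$. Its vertical tangent bundle $L=I^\perp$ is a Hermitian line bundle, with a connection $\nabla$ induced by $A$. The vertical projection $\theta=d_AI$ is an $L$-valued $1$-form, and we define $\varpi$ by
\begin{equation}\label{eq:varpi}
 d^\nabla\theta=F_A\times I=:\nu\varpi .
\end{equation}
Let $J_0$ be the almost complex structure which is $I$ on horizontal vectors and standard on the fibres. The antipodal map $\sigma$ reverses $J_0$, acts antilinearly on $L$, and preserves $\theta$ and $\nabla$. If $F_A=\nu\omega$, then $\varpi=\omega\times I$ is a non-degenerate $(2,0)$-form on the horizontal space.

The \emph{flat model} is the complex manifold $Z_0=\HH^2\times S^2$, with the trivial connection and $\varpi=\omega\times I$. It is the limit of this picture as $\nu\to0$. Both families of factors in $Z_0$ are complex submanifolds. The Levi form of a function $\rho$ on $\HH^2$, evaluated on the sum of a horizontal vector $\xi$ and a vertical vector $w$, is a positive multiple of
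\begin{equation}\label{eq:levi}
 \nabla^2\rho(\xi,\xi)+\nabla^2\rho(I\xi,I\xi)+O(|d\rho|\,|\xi|\,|w|).
\end{equation}
We shall use the inverse twistor construction in the following form.

\begin{theorem}[LeBrun \cite{Le89}]\label{thm:lebrun}
Let $Z$ be a complex $5$-manifold with a holomorphic contact distribution $\ker\theta$, preserved by a free antiholomorphic involution. The invariant rational curves $C$ which are transverse to $\ker\theta$ and have normal bundle $\mathcal O(1)^{\oplus4}$ form a real-analytic pseudo-Riemannian QK $8$-manifold, with non-zero scalar curvature. At $C$, the tangent space consists of the real holomorphic sections of $\ker\theta|_C$, the fibre of $\cQ$ consists of the real holomorphic vector fields on $C$, and the curvature of $\cQ$ is given by $d\theta|_{\ker\theta}$.
\end{theorem}

\subsection{Admissible four-planes}

\begin{definition}
A real $4$-plane $V\subset\HH^2$ is \emph{admissible} if it is not invariant under any $I\in S^2$ and meets every quaternionic line in dimension at most $2$. We denote by $\cG\subset\mathrm{Hom}(\R^4,\HH^2)$ the open set of frames spanning admissible planes.
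\end{definition}

\begin{lemma}\label{lem:admissible}
Admissible planes have the following properties.
\begin{enumerate}[(i)]
\item For every $I$, $\dim(V\cap IV)\le2$. For all but at most four $I$, $V\cap IV=0$.
\item The map $m\colon\cG\to\Lambda^2(\R^4)^*\otimes\R^3$, $v\mapsto(\omega(v_a,v_b))_{a,b}$, is a submersion.
\item If three vectors of an admissible frame are fixed, the admissible choices of the fourth form a connected set.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The first claim is immediate. Suppose that $V$ contains complex lines for two unit imaginary quaternions $u\ne\pm u'$. These lie in different quaternionic lines, so in suitable coordinates $V=\CC_u\oplus\CC_{u'}\subset\HH\oplus\HH$, where $\CC_u=\R+\R u$. If a third quaternionic line $\{(x,qx)\}$ met $V$ in a $2$-plane, then $\CC_{u'}=q\CC_u$ would be invariant under right multiplication by $u$, which is false. So $V$ contains no further complex line.

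(ii) Regard $v$ as a quaternionic $2\times4$ matrix, which has rank $2$. Up to sign, $m(v)=\mathrm{Im}(v^\dagger v)$. An element orthogonal to the image of $dm$ is a Hermitian matrix $b$ with imaginary entries such that $vb=0$. If $b\neq0$, then, being trace-free, it equals $pp^\dagger-qq^\dagger$ for some basis $p,q$ of $\ker v$. Since $\mathrm{Re}\,b=0$, the entries satisfy $q_a=O(p_a)$ for an orthogonal transformation $O$ of $\HH$. We are free to multiply $q$ on the right by a unit quaternion.

If $\det O=-1$, we may therefore assume that $O$ is a reflection in a hyperplane. The entries of $p-q\in\ker v\setminus\{0\}$ then lie on one real line, contradicting the real independence of the $v_a$. If $\det O=1$, we may assume that $O$ is left multiplication by a non-real element of some $\CC_u$. Then $\ker v$ is invariant under left multiplication by $u$, so it is spanned by a complex $2$-plane in $\CC_u^4$. Hence $v(\CC_u^4)$ has real dimension $4$ and equals $V$, which makes $V$ complex. Thus $b=0$.

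(iii) Let $U$ be the span of the three vectors. It lies in no quaternionic line, and at most one quaternionic line $\ell$ meets it in a $2$-plane. The forbidden vectors are those in $U$ and, if $\ell$ exists, those in $U+\ell$ or in $U+IU$, where $I$ preserves $U\cap\ell$. These subspaces have codimension at least $3$.
\end{proof}

Let $D\cong\ZZ_2^2$ be the diagonal subgroup of $\SO(3)$. It acts on $\R^4=\HH$ and on $\HH^2$ through conjugation by $i,j,k$. For a subgroup $\Gamma\subset D$, this is the only lift of $\Gamma\subset\SO(3)$ to $K$, up to conjugation by $\Sp(2)$. Indeed, the preimage of $\Gamma$ in $\Sp(1)$ has only one representation on $\HH^2$ in which $-1$ acts as $-1$. The centralisers of $\ZZ_2$ and $D$ in $\Sp(2)$ are $\mathrm U(2)$ and $\rO(2)$ respectively.

\begin{lemma}\label{lem:connected}
The space $\cG^\Gamma$ of equivariant admissible frames is $3$-connected for $\Gamma=1$, simply connected for $\Gamma=\ZZ_2$, and connected for $\Gamma=D$.
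\end{lemma}

\begin{proof}
We check that its complement in $\mathrm{Hom}_\Gamma(\R^4,\HH^2)$ has codimension at least $5$, $3$ and $2$ respectively. This holds for the non-injective maps. For $\Gamma=1$, the two kinds of inadmissible planes form sets of dimensions $8+2$ and $4+3+4$ in the $16$-dimensional Grassmannian.

In the other cases, a quaternionic line $\ell$ with $\dim(V\cap\ell)\ge3$ is unique, and so $\Gamma$-invariant. If there is no such line, a pair $\pm I$ preserving $V$ is likewise $\Gamma$-invariant. For conjugation by $i$, write $V=V^+\oplus V^-\subset\CC^2\oplus\CC^2j$. If $\ell$ exists, one summand is complex and the other meets its quaternionic span, which has codimension $2+1$. If $I=\pm i$, both summands are complex, which has codimension $4$. If $I\perp i$, then $V^-=IV^+$, which has codimension $4-1$. For $\Gamma=D$, a frame has the form $(a_0,a_1i,a_2j,a_3k)$ with $a_l\in\R^2$. It is inadmissible when three of the $a_l$ are parallel, or when they form two parallel pairs. Both conditions have codimension $2$.
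\end{proof}

\begin{example}\label{ex:model}
Let $\rho_k$ be the $2$-dimensional representation of $\rO(2)$ of weight $k$. Lift $\rO(2)\subset\SO(3)$ to $K$ by letting a reflection act as conjugation by $j$, and a rotation as
\[
 (x,y)\longmapsto(e^{it/2}xe^{-it/2},\,e^{3it/2}ye^{-it/2}).
\]
The plane $V=\{(zj,\,z+wj):z,w\in\CC\}$ is invariant and isomorphic to $\rho_1\oplus\rho_2$. It meets $0\oplus\HH$ exactly in $\CC j$. Every $3$-plane in $V$ meets $\CC j$, so none lies in a quaternionic line. Only $\pm i$ could preserve $V$, but $(j,1)i\notin V$. Hence $V$ is admissible.
\end{example}

\section{A universal \texorpdfstring{$\Sp(2)\Sp(1)$}{Sp(2)Sp(1)}-bundle}\label{sec:universal}

The classifying space $BK$ fibres over $B\SO(3)$, and its fibre $B\Sp(2)$ has $7$-skeleton $S^4$. We shall represent the base by one $4$-orbifold and the fibre by another.

\subsection{Two orbifolds}

The next lemma is a case of the construction of Grove and Ziller \cite[Theorem~C]{GZ}. We include a proof because we need the slice representations.

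\begin{lemma}\label{lem:sphere}
There is a homotopy $7$-sphere $P$ with a smooth $\SO(3)$-action such that each isotropy group is conjugate into a dihedral subgroup of $\rO(2)$ of order $6$ or $8$, and acts on the slice by $\rho_1\oplus\rho_2$. The group $D$ occurs as an isotropy group.
\end{lemma}

\begin{proof}
Let $\SO(3)$ act on the unit sphere $S^4$ of trace-free symmetric matrices. The orbit space is an interval. The principal isotropy group is $D$, and each singular orbit has isotropy $\rO(2)$, acting on $TS^4$ by $\rho_1\oplus\rho_2$. Both $\rho_1\oplus\rho_4$ and $\rho_2\oplus\rho_3$ restrict to the regular representation of $D$. They therefore glue to an equivariant rank $4$ bundle over $S^4$, having these fibres over the two singular orbits. Changing the gluing by $-1$ on the trivial summand reverses the relative orientation of the two halves. The circle $\SO(2)$ has one fixed point on each singular orbit, and localisation gives the Euler number $\pm\frac12(6\pm4)$. We choose the gluing for which it is $\pm1$. The unit sphere bundle $P$ is then a homotopy sphere.

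The isotropy group $\Gamma$ of a point of $P$ is conjugate into $D$, or fixes a non-zero vector of $\rho_4$ or of $\rho_3$. In each case the fibre of the vector bundle is isomorphic, as a $\Gamma$-module, to $\R\oplus\det\oplus\rho_1=\R\oplus\mathfrak{so}(3)$. So the slice is isomorphic to $TS^4|_\Gamma$. A unit vector in the trivial summand over a principal orbit has isotropy $D$.
\end{proof}

Put $S_1=P/\SO(3)$ and $S_2=S(\R^2\oplus\R^3)/D$, where $D$ acts trivially on $\R^2$. In both cases the standard representation $\R^3$ defines a bundle $\cQ_j\to S_j$. The fixed set of $D$ in $S(\R^2\oplus\R^3)=S^4$ is a circle.

\begin{lemma}\label{lem:bundles}
There are $K$-bundles $T_j\to S_j$, with associated bundles $\cQ_j$, and monomorphisms $\varphi_j\colon TS_j\to T_j$ with admissible images. Moreover, the pull-back of $T_2$ to $S^4$ can be taken to represent a generator of $\pi_4(B\Sp(2))=\ZZ$.
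\end{lemma}

\begin{proof}
Triangulate $S_j$ compatibly with the isotropy strata. Open edges have isotropy $1$, $\ZZ_2$ or $D$, open triangles have isotropy $1$ or $\ZZ_2$, and the higher simplices are free. At the vertices use Example~\ref{ex:model}. The bundle extends over edges by uniqueness of the lift to $K$. It extends over triangles because $\mathrm U(2)$ and $\Sp(2)$ are connected, and over the remaining simplices because $\Sp(2)$ is $2$-connected. However these extensions are chosen, $\varphi_j$ extends too, by Lemma~\ref{lem:connected}.

Over the fixed circle of $S_2$ we may start with $T_2=(\R\oplus\mathcal M)\otimes\HH$, where $\mathcal M$ is the M\"obius bundle. On $S^4$, the quotient $N=T_2/TS^4$ is isomorphic to $TS^4$ at each point, as a module over the isotropy group. So it has an invariant section with non-degenerate zeros. An odd number of them lie on the circle, since $N^D\cong\mathcal M$ there, and the others form orbits of even size. Hence $w_4(T_2)=w_4(N)\neq0$, and the class of $T_2$ in $\pi_4(B\Sp(2))$ is odd. Changing the extension over one free $4$-simplex of $S_2$ adds any multiple of $4$ to this class, so we can make it $\pm1$.
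\end{proof}

Choose points $x_j\in S_j$ with isotropy $D$, and $D$-fixed unit vectors $e_j\in (T_j)_{x_j}$ orthogonal to the image of $\varphi_j$. Since the centraliser of $D$ is $\rO(2)$, there is an equivariant isomorphism
\begin{equation}\label{eq:iso}
 (T_1)_{x_1}\longrightarrow(T_2)_{x_2},\qquad e_1\longmapsto-e_2,
\end{equation}
preserving $\omega$. Let $X$ be the union of $S_1$, $S_2$ and an arc with isotropy $D$ from $x_1$ to $x_2$. Using \eqref{eq:iso} along the arc, we obtain a $K$-bundle $T\to X$.

\subsection{Universality}

\begin{proposition}\label{prop:universal}
Every $K$-bundle over a CW complex of dimension at most $7$ is the pull-back of $T$ by a map to $BX$.
\end{proposition}

\begin{proof}
It suffices to find a map $Y\to BX$ such that the composite $Y\to BK$ is $7$-connected.

Write $B_1=BS_1$. The map $B_1\to B\SO(3)$ has fibre $P$, so it is $7$-connected. In particular, $B_1$ is simply connected, $\pi_2(B_1)=\ZZ_2$ and $\pi_3(B_1)=0$. Hence there is a $3$-connected map from the Moore space $R=S^2\cup_2e^3$ to $B_1$. Let $\xi=\R\oplus\cQ_1$, and let $S^\xi$ be its fibrewise one-point compactification. Then $BS_2=S^\xi|_{BD}$, and $BX$ is obtained by attaching this space to $B_1$ along the section at infinity. Projection to $BD$ gives a retraction $p\colon BX\to B_1$, with $\cQ=p^*\cQ_1$. Replace $p$ by a fibration $\cF\to B_1$ with a section. Its fibre $F$ is the Thom space of $\xi$ over the homotopy fibre of $BD\to B_1$, which is connected. Thus $F$ is $3$-connected, and $\pi_4(F)=\ZZ$ is generated by the sphere covering $S_2$.

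We claim that there is a fibrewise pointed map $S^\xi|_R\to\cF$ of degree one. Such maps can be added and subtracted, using the trivial summand of $\xi$. So it suffices to realise the degrees $4$ and $15$.

The obstructions to extending a map from one fibre over $R$ are additive, and they lie in $H^2(R;\pi_5F)$ and $H^3(R;\pi_6F)$. Both groups are killed by $2$, so degree $4$ is realised.

For degree $15$, let $D\subset A_5\subset\SO(3)$ be an icosahedral group. Let $R_0$ be the $3$-skeleton of $BA_5$ and $R_0^+$ its plus construction. The map $R_0\to B\SO(3)$ extends to $R_0^+$ and lifts to $B_1$. It is an isomorphism on $\pi_2(R_0^+)=H_2(A_5)=\ZZ_2$, because the binary icosahedral extension does not split. So we may assume that $R\to B_1$ factors through $R_0^+$. Let $\widetilde R_0\to R_0$ be the $15$-sheeted cover associated with $D$. The two maps from $\widetilde R_0$ to $B_1$, through $BD$ and through $R_0$, lift the same map to $B\SO(3)$ and are therefore homotopic. This gives a map to $\cF$ from the fibrewise wedge of copies of $S^\xi$ indexed by the sheets, of degree one on each copy. Since $\dim R_0=3<4$, the cover embeds fibrewise in $\xi$. Composing with the Pontryagin--Thom collapse, we obtain a map of degree $15$ over $R_0$. It extends over $R_0^+$, since that space is simply connected, the components of $\Omega^4F$ are simple, and $H^*(R_0^+,R_0)$ vanishes with any coefficients. The claim follows.

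Let $Y$ be the union of $B_1$ and $S^\xi|_R$ along the section at infinity. The claim gives a map $Y\to BX$ over $B_1$. The bundle $T$ in turn maps $BX$, over $B_1$, to the homotopy pull-back $\cB=B_1\times_{B\SO(3)}BK$. The fibre of $\cB\to B_1$ is $B\Sp(2)$, whose only reduced homology below degree $8$ is $H_4=\ZZ$. Hence, for $k\le7$,
\[
 H_k(Y,B_1)=H_{k-4}(R),\qquad H_k(\cB,B_1)=H_{k-4}(B_1).
\]
By the last assertion of Lemma~\ref{lem:bundles}, the map between these groups is induced, up to sign, by $R\to B_1$. It is therefore bijective for $k\le6$ and surjective for $k=7$. As $Y$ and $\cB$ are simply connected, $Y\to\cB$ is $7$-connected. So is $\cB\to BK$, whose fibre is $P$.
\end{proof}

\section{Approximate quaternion-K\"ahler structures: construction}\label{sec:approx}

Fix a sign $\varsigma=\pm1$. We look for a connection on $\cQ$ whose curvature is close to $\varsigma\omega$. Taking this connection as the unknown follows Fine's treatment of the four-dimensional equations \cite{Fi}.

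\subsection{Prescribing the curvature along the core}

The following is an application of Gromov's convex integration \cite[\S2.4]{Gr86}; compare McDuff's use of it for closed $2$-forms \cite{Mc}.

\begin{proposition}\label{prop:convex}
After a homotopy of $\varphi_j$ through admissible monomorphisms, there is a connection $A$ on $\cQ_j$ with $F_A=\varsigma\,\varphi_j^*\omega$.
\end{proposition}

\begin{proof}
We drop the index $j$ and absorb $\varsigma$ into $\omega$. We argue by induction over the simplices. Let $\Delta$ be a closed $d$-disc inside a $d$-simplex with isotropy $\Gamma$, such that the equation already holds near the complement of its interior in the simplex. Choose equivariant coordinates and trivialisations, so that $\varphi|_\Delta$ becomes a map $v\colon\Delta\to\cG^\Gamma$. All changes will be trivial near $\partial\Delta$.

It is enough to solve the equation on $T\Delta$. Indeed, adding to $A$ an invariant $1$-form vanishing along $\Delta$ changes the other components of $F_A$ at points of $\Delta$ arbitrarily. Once the equation holds at those points, Lemma~\ref{lem:admissible}(ii) and the equivariant implicit function theorem let us adjust $\varphi$ so that it holds nearby.

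There is nothing to solve if $d\le1$. Otherwise either $\Gamma=1$, or $\Gamma=\ZZ_2$ and $d=2$. Suppose that $F_{ab}=\omega(v_a,v_b)$ for $a,b<k$, where $2\le k\le d$; we shall achieve this for $a,b\le k$. For $x\in\Delta$, consider the frames $w\in\cG^\Gamma$ with $\omega(w_a,w_b)=F_{ab}(x)$ for $a,b<k$, and let $\cS_x$ be the component containing $v(x)$. By Lemma~\ref{lem:admissible}(ii), the map
\[
 m_k\colon\cS_x\longrightarrow\big((\R^3)^\Gamma\big)^{k-1},\qquad w\longmapsto(\omega(w_k,w_a))_{a<k},
\]
is open, and paths in $\cS_x$ persist when $x$ varies slightly. By Lemmas~\ref{lem:admissible}(iii) and \ref{lem:connected}, $\cS_x$ is invariant under multiplying $w_k$ by any non-zero real number. So the convex hull of the image of $m_k$ is the whole target.

Locally in $x$, we can therefore choose finitely many paths in $\cS_x$ from $v(x)$, such that the images of their endpoints surround $(F_{ka}(x))_a$. Near $\partial\Delta$ the constant path suffices. Take a finite cover of $\Delta$, and shrink each path to the constant one near the edge of its domain. Travel out and back along each path in turn, pausing at the endpoints for times determined by a partition of unity. This gives a smooth family of loops $\gamma_x\colon\R/\ZZ\to\cS_x$, which contracts to $v(x)$. By shortening the travelling time, we make the mean $\bar m(x)$ of $m_k\circ\gamma_x$ as close as we like to $(F_{ka}(x))_a$, while the loops stay in a fixed compact subset of $\cG^\Gamma$. Set
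\[
 v'(x)=\gamma_x(nx_k),\qquad
 A'=A+\frac1n\sum_{a<k}\Big(\int_0^{nx_k}\big(m_k(\gamma_x(s))-\bar m(x)\big)_a\,ds\Big)dx_a .
\]
For large $n$, the errors $F'_{ab}-\omega(v'_a,v'_b)$ with $a,b\le k$ are arbitrarily small. By Lemma~\ref{lem:admissible}(ii), a small change of $v'$ removes them.
\end{proof}

\subsection{A \texorpdfstring{$2$}{2}-convex twistor domain}

We call a function on a complex $5$-manifold \emph{$2$-convex} at a point if its Levi form there has at least four positive eigenvalues.

\begin{proposition}\label{prop:domain}
For small $\eps>0$ there is an $8$-orbifold $N_\eps\supset X$, with a $K$-structure restricting to $T$, a connection $A$ on $\cQ$, and a $\sigma$-invariant function $\Phi$ on its twistor space, such that the following hold for $\nu=\varsigma\eps^2$.
\begin{enumerate}[(a)]
\item The set $\{\Phi\le1\}$ is compact, and $\Phi<0$ over $X$.
\item Let $\eps\to0$ and $z_\eps\in\{\Phi\le1\}$. Over balls of a fixed radius about the base points of $z_\eps$, the metric and $(\nabla,J_0,\theta,\varpi)$ converge smoothly to the flat model, and $\Phi$ subconverges smoothly.
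\item Each such limit of $\Phi$ is $2$-convex at the limit of $z_\eps$.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Step 1: tubes.} Let $N_j$ be the total space of the orthogonal complement of $\varphi_j(TS_j)$ in $T_j$. Its tangent bundle is isomorphic to the pull-back of $T_j$, which gives it a $K$-structure. Pull back the connection of Proposition~\ref{prop:convex}, and add a $1$-form vanishing along $S_j$ so that $F_A=\varsigma\omega$ at the points of $S_j$. Multiply the metric by $\eps^{-2}$, and let $y$ be the rescaled normal vector. Where $|y|$ is bounded, $F_A=\nu(\omega+O(\eps))$ with all derivatives. So the data near $x\in S_j$ converge to the flat model, in which $S_j$ becomes an admissible plane $V_x$ and $y$ becomes the projection to $V_x^\perp$.

\emph{Step 2: convexity of the tubes.} The set $\Sigma=\{(x,I):V_x\cap IV_x\ne0\}$ is compact, and it has finite fibres by Lemma~\ref{lem:admissible}(i). For any $\Lambda_0$ there is a positive $\sigma$-invariant function $H$ on the sphere bundle of $\cQ_j$ with
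\begin{equation}\label{eq:H}
 \Delta_{S^2}H>\Lambda_0\big(H+|d_{S^2}H|^2/H\big)\qquad\text{on }\Sigma .
\end{equation}
Indeed, on one fibre we need only prescribe finitely many $2$-jets, and the inequality persists on nearby fibres. It is convex in $H$, so we can use a partition of unity on $S_j$ and average over the finite groups. Put
\[
 \Phi_1=(|y|^2+\eta)H,\qquad 0<\eta<1/(4\max H).
\]
In the flat model, the horizontal Levi form of $|y|^2$ is non-negative with kernel $V_x\cap IV_x$. So $\Phi_1$ is $2$-convex off $\Sigma$. On $\Sigma$ the kernel is a complex line. By \eqref{eq:levi}, for $\xi$ orthogonal to that line and $w$ vertical, the Levi form of $\Phi_1$ is at least
\[
 cH|\xi|^2-C|y|\,(H+|d_{S^2}H|)\,|\xi||w|+c\,(|y|^2+\eta)(\Delta_{S^2}H)\,|w|^2,
\]
with $c,C>0$ independent of $H$. For large $\Lambda_0$ this is positive definite. Hence $\Phi_1$ is $2$-convex everywhere in each flat model.

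\emph{Step 3: growing a finger.} Choose $t_0$ such that $\Phi_1>3$ for $|y|\ge t_0-2$. In the flat model at $x_j$, let $t$ be the coordinate along $e_j$, let $r$ be the distance to $\R e_j$, and put $n=\nabla r$. Fix $r_0<1/4$ such that $\Phi_1<1$ over the closed ball of radius $3r_0$. For $0<\delta<r_0$, let $g(r)$ be non-decreasing, equal to $\sqrt{r^2+\delta^2}$ for $r\le r_0$ and to $2r_0$ for $r\ge2r_0$, with derivatives bounded independently of $\delta$ for $r\ge r_0$. Let $\psi(t)$ be a cut-off function, equal to $0$ for $t\le-r_0$ and to $1$ for $t\ge0$, and put $b=\psi(t)(g(r)-2r_0)$. The gradient of $b$ is bounded and its Hessian is bounded below, independently of $\delta$. By \eqref{eq:levi} we can fix $\mu\in(0,1)$ such that $\Phi_1+\mu b$ is $2$-convex on $\{\Phi_1\le3\}$ for every $\delta$.

Let $s_*=1+2\mu r_0$. Given $c_1>0$ and a sufficiently small $\delta_1\in(0,\mu r_0/10)$, choose a smooth non-decreasing concave function $f$ with
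\[
 f(s)=s\ \ (s\le s_*-\delta_1),\qquad f(s)=f_\infty<s_*\ \ (s\ge2),\qquad |f''|\le \frac{c_1}{s_*-f}.
\]
To find it, solve $f''=-c_1/(2(s_*-f))$ from $s_*-\delta_1/2$ until $f'$ vanishes, and smooth the two junctions. The derivative does vanish before $f$ reaches $s_*$, because $\int df/(s_*-f)$ diverges. Define
\[
 \Phi_2=f(\Phi_1)+\mu b .
\]
This is $2$-convex where $\Phi_1<s_*-\delta_1$. Consider the remaining points of $\{\Phi_2\le1\}$. There $f(\Phi_1)>1$, so $b<0$. This forces $r<2r_0$ and $t>2r_0$, and consequently
\begin{equation}\label{eq:thin}
 \mu r\le\mu g\le s_*-f(\Phi_1)\le\delta_1 .
\end{equation}
The horizontal gradient $2Hf'y+\mu(r/g)n$ differs from $w_0=2Hf'te_j+\mu(r/g)n$ by at most $(r/t)|w_0|\le|w_0|/20$. Let $\ell$ be a horizontal complex line orthogonal to this gradient, and let $\pi_\ell$ be the projection to it. The trace of $\nabla^2g$ on $\ell$ is $q/g$, where
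\[
 q=2-|\pi_\ell e_j|^2-(r/g)^2|\pi_\ell n|^2 .
\]
If $q<1/10$, then $w_0\ne0$, and every vector in the span of $e_j$ and $n$ has at least $9/10$ of its squared length in $\ell$. This contradicts the orthogonality, so $q\ge1/10$. Since $\Phi_1$ is horizontally convex, \eqref{eq:thin} shows that the trace of $\nabla^2\Phi_2$ on $\ell$ is at least
\[
 \frac{\mu}{10g}-C|f''|\ \ge\ \frac{\mu^2/10-Cc_1}{s_*-f}.
\]
We fix $c_1$ so that this is positive, then $\delta_1$ and $f$, and then $\delta$ such that $f_\infty+\mu\delta<s_*$. By compactness, for large $\kappa$ the horizontal Levi form of $e^{\kappa\Phi_2}$ is positive definite at all the points just considered with $t\le t_0+1$. Thus $e^{\kappa\Phi_2}$ is $2$-convex on $\{\Phi_2\le1,\ t\le t_0+1\}$. Also, $\Phi_2<c_0$ over $V_{x_j}$ and over the ray $\R_{\ge0}e_j$, for some $c_0<1$. We use the same constants for $j=1,2$.

\emph{Step 4: gluing.} Using rescaled equivariant coordinates at $x_j$, linear on the fibres of $N_j$, define $\Phi_2$ by the same formula over
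\[
 \{|y|<t_0-1\}\cup\{r<1,\ 0<t<t_0+1\}\subset N_j .
\]
Let $N_\eps$ be the union of these two orbifolds along $\{r<1,\ |t-t_0|<1\}$, identified by the affine map with linear part \eqref{eq:iso} taking $t_0e_1$ to $t_0e_2$. The two functions $\Phi_2$ agree on the overlap. Trivialise $\cQ$ there by radial parallel transport from the centre, where we use the frame transported from $x_j$. Then both forms $\omega$ are $O(\eps)$-close to the constant form $\omega_0$, and both connection forms are $\nu(\frac12\iota_x\omega_0+O(\eps))$, with $x$ the position vector from the centre. Interpolate with an invariant cut-off function, projecting the interpolated form back to the $\mathrm{GL}(8,\R)$-orbit of $\omega_0$. This preserves $F_A=\nu(\omega+O(\eps))$. The function $\Phi=(e^{\kappa\Phi_2}-e^{\kappa c_0})/(e^{\kappa}-e^{\kappa c_0})$ has the required properties.
\end{proof}

\section{Approximate quaternion-K\"ahler structures: integrability}\label{sec:integrability}

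We keep the data of Proposition~\ref{prop:domain} and write $Z_t=\{\Phi<t\}$ for $t>0$. These domains have uniformly bounded geometry, but their volume tends to infinity as $\eps\to0$. All constants in this section are independent of small $\eps$.

\subsection{The integrability tensor}

For a $\sigma$-invariant $L$-valued $1$-form $\beta$, small in $C^4$, replace $(\theta,\varpi)$ by $(\theta+\nu\beta,\ \varpi+d^\nabla\beta)$, keeping the same names. Then $d^\nabla\theta=\nu\varpi$ still holds. In the complexified tangent bundle, set
\[
 \cD=T^{1,0}_{J_0}\cap\ker\theta,\qquad
 T^{0,1}=\{U\in\ker\theta:\varpi(U,\cD)=0\},\qquad
 \cE(\beta)=\varpi|_{T^{0,1}} .
\]
As $\varpi$ is non-degenerate on $\cD$, we have $\ker\theta=\cD\oplus T^{0,1}$, and $T^{0,1}$ defines an almost complex structure $J$ close to $J_0$. Both $J$ and $\cE\in\Omega^{0,2}(L)$ are smooth functions of the $1$-jet of $\beta$. In the flat model $\cE$ vanishes, so $\sup|\cE(0)|\to0$ as $\eps\to0$.

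Let $\mathsf R$ be the vertical $L^{-1}$-valued vector of $J_0$-type $(1,0)$ with $\theta(\mathsf R)=1$, and put $\alpha=\iota_{\mathsf R}\varpi$. Denote by $d'$ and $F'$ the exterior derivative and curvature of the connection $\nabla+\nu\alpha$. On $\Omega^{0,q}(L)$, let $\db$ be the $(0,q+1)$-part of $d'$. We write $[\cE]$ for any expression linear in $(\cE,\nabla\cE)$ whose coefficients are uniformly smooth functions of the $2$-jet of $\beta$.

\begin{lemma}\label{lem:identities}
The Nijenhuis tensor of $J$ and $(F')^{0,2}$ are of the form $[\cE]$, and $\db\cE=[\cE]\cdot\cE$. If $\cE=0$, then $J$ is integrable and $\theta$ defines a holomorphic contact distribution. For $u\in\Omega^{0,1}(L)$ small in $C^1$,
\begin{equation}\label{eq:variation}
 |\cE(\beta+u)|\le C|\cE(\beta)+\db u|+C\|u\|_{C^1}\big(\|u\|_{C^1}+|\cE(\beta)|\big).
\end{equation}
\end{lemma}

\begin{proof}
The form $\varpi'=\varpi+\alpha\wedge\theta$ satisfies $d'\theta=\nu\varpi'$ and $\iota_{\mathsf R}\varpi'=0$. So $\iota_U\varpi'$ is linear in $\cE$ for $U\in T^{0,1}$. For sections $U,U'$ of $T^{0,1}$ and any $W$, it follows that
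\[
 \theta([U,U'])=-\nu\cE(U,U'),\qquad d'\varpi'(U,U',W)=-\varpi'([U,U'],W)+[\cE].
\]
Moreover $\nu\,d'\varpi'=F'\wedge\theta$, so $d'\varpi'$ vanishes on $\ker\theta$. Taking $W\in\cD$ proves the claim about the Nijenhuis tensor, and then $W=\mathsf R$ proves that about $F'$. The vanishing of $(d'\varpi')^{0,3}$ expresses $\db\cE$ as a product of the Nijenhuis tensor and $(\varpi')^{1,1}$, which is linear in $\cE$. If $\cE=0$, brackets with $T^{0,1}$ also preserve $\ker\theta$, so this distribution is holomorphic. It is contact because $\varpi|_\cD$ is non-degenerate.

When $u$ is added to $\beta$, a vector $U\in T^{0,1}$ moves, to first order, to $U-\nu u(U)\mathsf R+W$ with $W\in\cD$. Since $\varpi(T^{0,1},\cD)=0$, the first-order change in $\cE$ is $(d^\nabla u+\nu\alpha\wedge u)^{0,2}=\db u$. This gives \eqref{eq:variation}.
\end{proof}

In particular, $\db^2$ is a first-order operator with coefficients $[\cE]$.

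\subsection{The linearised equation}

By Proposition~\ref{prop:domain}, on $Z_1$ the Levi form of $\Phi$ is bounded and has four eigenvalues at least $2c$, for some $c>0$. Modify the Hermitian metric by a smooth positive function of the Levi endomorphism, which equals $1$ on $[c,\infty)$ and is large on $(-\infty,0]$. For the new metric, any two or three eigenvalues have sum at least $c$. After decreasing $c$, this persists for small $\beta$, if we take the $J$-invariant part of the metric.

Let $\Psi=\chi(\Phi)$, with $\chi$ convex and $\chi'\ge\Lambda$, and take norms and adjoints with weight $e^{-\Psi}$. For large $\Lambda$, H\"ormander's estimate \cite[\S3.1]{Ho} gives
\begin{equation}\label{eq:hormander}
 c\int\chi'|v|^2e^{-\Psi}\le\|\db v\|^2+\|\db^*v\|^2
\end{equation}
for compactly supported $v\in\Omega^{0,q}(L)$, $q=2,3$. Its proof is an integration by parts which does not use integrability. It bounds the Levi term of $\Psi$ by a multiple of the right-hand side plus $C\|v\|^2$. Here $C$ is independent of $\Psi$, and depends only on $C^2$ bounds for $J$ and the metric and $C^1$ bounds for the connection. Put $\Box=\db\db^*+\db^*\db$. Applying \eqref{eq:hormander} to $\zeta v\in H^1_0$, for a real Lipschitz function $\zeta$, we obtain the Agmon-type inequality
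\begin{equation}\label{eq:agmon}
 c\int\chi'\zeta^2|v|^2e^{-\Psi}\le\mathrm{Re}\,\langle\Box v,\zeta^2v\rangle+C\int|d\zeta|^2|v|^2e^{-\Psi}.
\end{equation}

\begin{lemma}\label{lem:linear}
There is an absolute integer $a>0$ with the following property. Fix $k\ge4$, let $\lambda$ be large, and let $t\in[\frac12,\frac34]$ and $E\le1$. Suppose that $\beta$ is smooth and $C^4$-small on $Z_{t+6/\lambda}$, with
\[
 |\nabla^l\beta|\le\lambda^l,\qquad|\nabla^l\cE|\le\lambda^lE\qquad(l\le k+10).
\]
Then there is a $\sigma$-invariant $u\in\Omega^{0,1}(L)$ on $Z_t$ such that
\[
 |\nabla^lu|\le C_k\lambda^{l+a}E\quad(l\le k),\qquad|\db u+\cE|\le C_k\lambda^a(E+e^{-c\lambda})E .
\]
\end{lemma}

\begin{proof}
Put $h=1/\lambda$ and $\chi(s)=\Lambda s+\lambda^3\chi_0((s-t)/h)$. Here $\chi_0$ is a fixed smooth convex function, which vanishes on $(-\infty,1]$ and has slope $1$ on $[2,\infty)$. So $\Psi=\Lambda\Phi$ on $Z_{t+h}$, while $\Psi\ge\lambda^3$ and $\chi'\ge\lambda^4$ outside $Z_{t+3h}$. Let $\zeta_1$ and $\zeta_2$ be cut-off functions of $\Phi$, decreasing from $1$ to $0$ on $[t+3h,t+4h]$ and $[t+4h,t+5h]$ respectively. By \eqref{eq:hormander} and G\aa rding's inequality, the Dirichlet problem
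\[
 \Box w=-\zeta_1\cE,\qquad w\in H^1_0(Z_{t+6h}),
\]
has a unique solution, which is therefore $\sigma$-invariant. Set $u=\db^*w$ and $v=\db w$. On $Z_t$ we have $\db u+\cE=-\db^*v$.

Fix $z\in Z_{t+h}$, and let $d_z$ be the distance from $z$. By bounded geometry, there is a constant $\tau$ such that $\int_{Z_1}e^{-2\tau d_z}\le C$. Write $\|\cdot\|_z=\|e^{-\tau d_z}\cdot\|$, and fix $\Lambda$ large compared with $\tau^2$. Then \eqref{eq:agmon} with $\zeta=e^{-\tau d_z}$ gives $\|w\|_z\le CE$. On $Z_{t+h}$ the weight is independent of $\lambda$. So interior elliptic estimates, on balls of radius comparable to $h$, give
\begin{equation}\label{eq:w}
 |\nabla^lw|\le C_k\lambda^{l+5}E\qquad\text{on }Z_{t+h/2},\quad l\le k+1 .
\end{equation}
This proves the bound for $u$. On balls of radius $\lambda^{-4}$ the oscillation of $\Psi$ is bounded, and interior $L^2$ estimates on such balls give $\|\nabla^lw\|_z\le C\lambda^8E$ over $Z_{t+5h}$, for $l\le2$.

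It remains to estimate $v$, which satisfies
\begin{equation}\label{eq:v}
 \Box v=-\zeta_1\db\cE-\db\zeta_1\wedge\cE+(\db^*\db^2-\db^2\db^*)w .
\end{equation}
By Lemma~\ref{lem:identities}, the first and last terms have $\|\cdot\|_z$-norm at most $C\lambda^aE^2$ over $Z_{t+5h}$, for an absolute $a$. The middle term is supported where $\Psi\ge\lambda^3$, so its norm is at most $Ce^{-\lambda}E$. Now apply \eqref{eq:agmon} to $v$, with
\[
 \zeta=\zeta_2\exp\!\big(-\tau d_z-c_2\lambda^2(\Phi-t-3h)_+\big).
\]
For small $c_2>0$, the derivative of the exponential is absorbed by the left-hand side. On the support of $d\zeta_2$ the exponential is at most $e^{-c_2\lambda}e^{-\tau d_z}$. After increasing $a$, the $L^2$ norm of $v$ on the part of $Z_{t+h}$ within unit distance of $z$ is thus at most $C\lambda^a(E+e^{-c_2\lambda})E$. On $Z_{t+h/2}$, the right-hand side of \eqref{eq:v} is pointwise at most $C\lambda^aE^2$, by \eqref{eq:w}. An interior gradient estimate, with a final increase of $a$, now bounds $\db^*v$ on $Z_t$ as required.
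\end{proof}

\subsection{The iteration}

\begin{theorem}\label{thm:integrable}
For small $\eps$ there is a $\sigma$-invariant form $\beta$ on $Z_{1/2}$ with $\cE(\beta)=0$. It can be chosen so that $\|\beta\|_{C^4}\to0$ as $\eps\to0$.
\end{theorem}

\begin{proof}
Put $p=4a+8$, $k=5p+25$ and $\lambda_{n+1}=\lambda_n^{5/4}$. Fix $\lambda_0$ large, and take $\eps$ so small that $|\cE(0)|\le\lambda_0^{-p}$. Starting from $\beta_0=0$ on $Z_{3/4}$, we construct invariant forms $\beta_n$ on $Z_{t_n}$, where $t_{n+1}=t_n-C/\lambda_{n+1}$, such that
\begin{equation}\label{eq:induction}
 |\cE(\beta_n)|\le\lambda_n^{-p},\qquad\|\beta_n\|_{C^k}\le\lambda_n^k,\qquad\|\beta_n-\beta_{n-1}\|_{C^4}\le\lambda_n^{-1}.
\end{equation}
For large $\lambda_0$, all $t_n$ exceed $1/2$ and all $\beta_n$ are $C^4$-small.

Given $\beta_n$, write $\lambda=\lambda_{n+1}$. Let $\beta'$ be its mollification at scale $1/\lambda$, in normal coordinates and radial gauge, by a compactly supported radial kernel whose moments of orders $1,\dots,k$ vanish. This commutes with $\sigma$ and the isotropy groups, and
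\[
 \|\beta'-\beta_n\|_{C^4}\le C\lambda^{4-k}\lambda^{4k/5}\le\lambda^{-p},\qquad\|\beta'\|_{C^l}\le C_l\lambda^{l-4}\quad(l\ge4).
\]
Hence $|\cE(\beta')|\le2\lambda^{-4p/5}$, and $|\nabla^l\cE(\beta')|\le C_l\lambda^l$ for every $l$. Interpolating with a sufficiently high derivative, on balls of radius $1/\lambda$, we see that Lemma~\ref{lem:linear} applies with $E=\lambda^{-3p/4}$. Set $\beta_{n+1}=\beta'+u$. By \eqref{eq:variation},
\[
 |\cE(\beta_{n+1})|\le C\lambda^{2a+2-3p/2}+C\lambda^ae^{-c\lambda}\le\lambda^{-p}.
\]
Also $\|u\|_{C^l}\le C\lambda^{l-2a-6}$ for $l\le k$, which gives the other two inequalities in \eqref{eq:induction}. So $\beta_n$ converges in $C^4(Z_{1/2})$ to a solution, of norm at most $\sum\lambda_n^{-1}$. We may let $\lambda_0\to\infty$ as $\eps\to0$.
\end{proof}

\begin{remark}
Combining $\db$-estimates with Nash--Moser iteration goes back to Hamilton's work on complex manifolds with boundary \cite{Ham}. Here $J$ is not integrable during the iteration, and no integrable background is available. The steep weight in Lemma~\ref{lem:linear} replaces the $\db$-Neumann condition: it makes the errors created near the boundary exponentially small in the interior.
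\end{remark}

\section{Torsion-free structures on open manifolds}\label{sec:main}

\subsection{The universal orbifold}

\begin{theorem}\label{thm:orbifold}
For every $s\ne0$ there is a connected QK $8$-orbifold $Q$ of scalar curvature $s$, such that every $K$-bundle over a complex of dimension at most $7$ is the pull-back of $TQ$ by a map to $BQ$.
\end{theorem}

\begin{proof}
Take $\beta$ from Theorem~\ref{thm:integrable}. Then $J$ is of class $C^3$. By Lemma~\ref{lem:identities} and the Newlander--Nirenberg theorem \cite{NW}, $Z_{1/2}$ is a complex contact orbifold with real structure $\sigma$.

Over a ball of fixed radius about any $x\in X$, in normal coordinates and radial gauge, $(J,\theta,\varpi)$ tends in $C^3$ to the flat model as $\eps\to0$. Consider the equation saying that the graph of an even map $S^2\to T_xN_\eps$ is $J$-holomorphic. In the flat model, its linearisation at zero is the $\db$-operator on real sections of $\mathcal O(1)^{\oplus4}$. This is surjective, and its kernel consists of the constant maps. By the implicit function theorem, for small $\eps$ and every $x$ near $X$ there is a unique small solution $C_x$ with mean zero. It depends differentiably and equivariantly on $x$. It is transverse to $\ker\theta$ and has normal bundle $\mathcal O(1)^{\oplus4}$, as both conditions are open. The derivative of $x\mapsto C_x$ is an isomorphism onto the real holomorphic normal fields, since this holds in the flat model.

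Applied in the uniformising charts, Theorem~\ref{thm:lebrun} makes a connected neighbourhood $Q$ of $X$ a pseudo-Riemannian QK orbifold. Normalise its form $\omega'$ so that the curvature of $\cQ$ is $\nu\omega'$. By \eqref{eq:varpi}, $\omega'$ is obtained by evaluating $\varpi$ on the holomorphic normal fields of $C_x$. So $\omega'-\omega\to0$ uniformly on $X$ as $\eps\to0$. The metric is therefore positive definite, and $TQ|_X\cong T$ as $K$-bundles. The choice of $\varsigma$ and a homothety give scalar curvature $s$, and Proposition~\ref{prop:universal} gives universality.
\end{proof}

\subsection{The \texorpdfstring{$h$}{h}-principle and its consequences}

We use the theorem of Gromov and Phillips \cite{Gr69,Ph}. Let $M$ be open and let $W$ be a foliated manifold. Then every bundle map $TM\to TW$ which is fibrewise transverse to the foliation is homotopic, through such bundle maps, to the differential of a smooth map.

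\begin{theorem}\label{thm:main}
Let $M$ be an open $8$-manifold and let $s\ne0$. Every $\Sp(2)\Sp(1)$-structure on $M$ is homotopic to a torsion-free one, whose metric has scalar curvature $s$ and holonomy group equal to $\Sp(2)\Sp(1)$.
\end{theorem}

\begin{proof}
Let $P_M$ and $P_Q$ be the $K$-frame bundles of $M$ and of the orbifold $Q$ of Theorem~\ref{thm:orbifold}. Both are manifolds. The fibres of $W=P_M\times_KP_Q\to Q$ form a foliation of codimension $8$, with a transverse QK structure. Since $M$ has the homotopy type of a complex of dimension at most $7$, its classifying map lifts to $BQ=EK\times_KP_Q$. Equivalently, $W\to M$ has a section. Along this section, the normal bundle of the foliation is isomorphic to $TM$ as a $K$-bundle. Lift this isomorphism to a bundle map $TM\to TW$, and deform it to the differential of a map transverse to the foliation. Pulling back the transverse structure along the deformation gives a homotopy of $K$-structures on $M$. It starts at the given structure and ends at one locally isomorphic to that of $Q$.

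A QK metric with $s\ne0$ is locally irreducible. By Berger's theorem, it has holonomy $K$ unless it is locally symmetric \cite[Ch.~10 and 14]{Be}. In the latter case, by analyticity, all of $Q$ would be modelled on one simply connected symmetric space $Q_0$. Every $K$-bundle over $S^4$ is the tangent bundle of the total space of a rank $4$ bundle. Applying the first paragraph to these total spaces, and developing, we would find that $\pi_4(Q_0)\to\pi_4(BK)=\ZZ^2$ is onto. But $Q_0$ is contractible, or is one of $\HH\mathbb P^2$, $\mathrm{Gr}_2(\CC^4)$ and $\mathrm G_2/\SO(4)$, so $\pi_4(Q_0)$ has rank at most one.
\end{proof}

\begin{corollary}
An open $8$-manifold $M$ admits a metric with holonomy $\Sp(2)\Sp(1)$ if and only if it is spin and $TM$ has an oriented subbundle of rank $3$. Both signs of the scalar curvature then occur.
\end{corollary}

\begin{proof}
The group $K$ lifts to $\mathrm{Spin}(8)$ as the preimage of $\SO(3)\times\SO(5)$ under a half-spin representation \cite{CV}. So a $K$-structure exists exactly when $M$ has a spin structure for which that half-spin bundle has an oriented subbundle of rank $3$. As $M$ is open, the other half-spin bundle has a nowhere vanishing section. Clifford multiplication on this section identifies the first bundle with $TM$.
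\end{proof}

\begin{corollary}\label{cor:closed}
Let $M$ be a closed connected $8$-manifold with an $\Sp(2)\Sp(1)$-structure, let $x\in M$ and let $s\ne0$. Then $M\setminus\{x\}$ has a QK metric of scalar curvature $s$. For any neighbourhood $U$ of $x$, the given structure is homotopic on $M$ to one whose torsion is supported in $U$.
\end{corollary}

\begin{proof}
Apply Theorem~\ref{thm:main} to $M\setminus\{x\}$, obtaining a smooth homotopy $\Omega_t$. For the second claim, take $\Omega_{\psi(y)}$ at each point $y$, where $\psi$ vanishes near $x$ and $1-\psi$ is supported in $U$.
\end{proof}

For example, the complement of a point in a compact hyperk\"ahler $8$-manifold, or in a compact quotient of the quaternionic hyperbolic plane, has a QK metric of positive scalar curvature. The complement of a point in $\HH\mathbb P^2$ has one of negative scalar curvature.

\begin{remark}
In the language of \cite{FS}, every homotopy class on an open $8$-manifold contains a stationary point of the harmonic flow with zero energy. Unlike that flow, our homotopy changes the metric, as it must.

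The dimension is used essentially in Section~\ref{sec:universal}. Below degree $8$, the rational cohomology of $BK$ is concentrated in degrees $0$ and $4$, so a $4$-dimensional orbifold core can be universal. For $\Sp(n)\Sp(1)$ with $n\ge3$ there are rational classes in degrees strictly between $2n$ and $4n$, and we do not know whether the $h$-principle holds.
\end{remark}

\begin{thebibliography}{HLW26}
\addcontentsline{toc}{section}{References}
\small

\bibitem[Ada79]{Ad} M. Adachi, \emph{Construction of complex structures on open manifolds}, Proc. Japan Acad. Ser. A \textbf{55} (1979), 222--224.

\bibitem[Bes87]{Be} A. L. Besse, \emph{Einstein manifolds}, Springer, 1987.

\bibitem[Biq00]{Bi} O. Biquard, \emph{M\'etriques d'Einstein asymptotiquement sym\'etriques}, Ast\'erisque \textbf{265} (2000).

\bibitem[Bry96]{Br} R. L. Bryant, \emph{Classical, exceptional, and exotic holonomies: a status report}, S\'emin. Congr. \textbf{1}, Soc. Math. France, 1996, 93--165.

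\bibitem[\v CV98]{CV} M. \v Cadek and J. Van\v zura, \emph{Almost quaternionic structures on eight-manifolds}, Osaka J. Math. \textbf{35} (1998), 165--190.

\bibitem[Fin11]{Fi} J. Fine, \emph{A gauge theoretic approach to the anti-self-dual Einstein equations}, arXiv:1111.5005.

\bibitem[FSE24]{FS} U. Fowdar and H. N. S\'a Earp, \emph{Harmonic flow of quaternion-K\"ahler structures}, J. Geom. Anal. \textbf{34} (2024).

\bibitem[GL88]{GL} K. Galicki and H. B. Lawson, \emph{Quaternionic reduction and quaternionic orbifolds}, Math. Ann. \textbf{282} (1988), 1--21.

\bibitem[GLA26]{GLA} \emph{The Gromov--Landweber--Adachi problem concerning complex structures on open manifolds}, preprint, arXiv:2612.37064.

\bibitem[Gro69]{Gr69} M. Gromov, \emph{Stable mappings of foliations into manifolds}, Izv. Akad. Nauk SSSR Ser. Mat. \textbf{33} (1969), 707--734.

\bibitem[Gro86]{Gr86} M. Gromov, \emph{Partial differential relations}, Springer, 1986.

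\bibitem[GZ00]{GZ} K. Grove and W. Ziller, \emph{Curvature and symmetry of Milnor spheres}, Ann. of Math. \textbf{152} (2000), 331--367.

\bibitem[Hae70]{Hae} A. Haefliger, \emph{Feuilletages sur les vari\'et\'es ouvertes}, Topology \textbf{9} (1970), 183--194.

\bibitem[Ham77]{Ham} R. S. Hamilton, \emph{Deformation of complex structures on manifolds with boundary. I}, J. Differential Geom. \textbf{12} (1977), 1--45.

\bibitem[H\"or65]{Ho} L. H\"ormander, \emph{$L^2$ estimates and existence theorems for the $\bar\partial$ operator}, Acta Math. \textbf{113} (1965), 89--152.

\bibitem[HLW26]{HLW} Z. Hu, K. Liu and X. Wan, \emph{Transverse rational curves and the LeBrun--Salamon conjecture}, arXiv:2610.10410.

\bibitem[Lan74]{La} P. S. Landweber, \emph{Complex structures on open manifolds}, Topology \textbf{13} (1974), 69--75.

\bibitem[LeB89]{Le89} C. LeBrun, \emph{Quaternionic-K\"ahler manifolds and conformal geometry}, Math. Ann. \textbf{284} (1989), 353--376.

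\bibitem[LeB91]{Le91} C. LeBrun, \emph{On complete quaternionic-K\"ahler manifolds}, Duke Math. J. \textbf{63} (1991), 723--743.

\bibitem[McD87]{Mc} D. McDuff, \emph{Applications of convex integration to symplectic and contact geometry}, Ann. Inst. Fourier \textbf{37} (1987), 107--133.

\bibitem[NW63]{NW} A. Nijenhuis and W. B. Woolf, \emph{Some integration problems in almost-complex and complex manifolds}, Ann. of Math. \textbf{77} (1963), 424--489.

\bibitem[Oli79]{Ol} R. Oliver, \emph{Weight systems for $\SO(3)$-actions}, Ann. of Math. \textbf{110} (1979), 227--241.

\bibitem[Ope26]{OAI} OpenAI, \emph{Contact Fano manifolds and the LeBrun--Salamon conjecture}, preprint, September 2026.

\bibitem[Phi70]{Ph} A. Phillips, \emph{Smooth maps transverse to a foliation}, Bull. Amer. Math. Soc. \textbf{76} (1970), 792--797.

\bibitem[PS91]{PS} Y. S. Poon and S. Salamon, \emph{Quaternionic K\"ahler $8$-manifolds with positive scalar curvature}, J. Differential Geom. \textbf{33} (1991), 363--378.

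\bibitem[Sal82]{Sa} S. Salamon, \emph{Quaternionic K\"ahler manifolds}, Invent. Math. \textbf{67} (1982), 143--171.

\end{thebibliography}
\end{document}
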